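\documentclass{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\mc}{\mathcal}
\newcommand{\ov}{\overline}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\rel}{\mathrm{rel}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}

\title[Zero-cycles on surfaces over number fields]{On the weak Mordell--Weil theorem for zero-cycles on surfaces}
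\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be any smooth projective surface over a number field. Assuming that Tate--Shafarevich groups of abelian varieties over number fields are finite, we prove that $CH_0(X)/n$ is finite for every $n>0$. The main step concerns the third unramified cohomology group, which controls the kernel of the \'etale cycle map. Under the same assumption, its everywhere locally trivial classes form a finite group. This group vanishes for abelian surfaces, and for simply connected surfaces with a zero-cycle of degree one.

Unconditionally, we show that each such class is killed by the function field of a simply connected variety with non-empty Brauer--Manin set.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, projective, geometrically connected surface over a number field $k$. Colliot-Th\'el\`ene and Scavia \cite{CTSc} ask whether Jannsen's cycle map
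\[CH^2(X)\to H^4_{\mathrm{cont}}(X,\Z_\ell(2))\]
is injective on $\ell$-primary torsion. Such questions are motivated by the conjecture that $CH_0(X)=CH^2(X)$ is finitely generated. For a curve, the first half of the proof is the weak Mordell--Weil theorem, which rests on the injectivity of the cycle map modulo $n$. For a surface one only has the Bloch--Ogus sequence
\begin{equation}\label{BO}
H^3(X,\mu_n^{\otimes2})\to H^3_\nr(X,\mu_n^{\otimes2})\to CH^2(X)/n\to H^4(X,\mu_n^{\otimes2}).
\end{equation}
Write $H^3_\nr(X)=H^3_\nr(X,\Q/\Z(2))$. The global part of the problem is to control
\[\Sha(X)=\Ker\Big[H^3_\nr(X)\to\prod_vH^3_\nr(X_{k_v})\Big].\]

The closest earlier results are the following.

(a) Salberger \cite{Sal} proved local-global theorems for zero-cycles on conic bundles over $\PP^1_k$. If $H^2(X,\OO_X)=0$, the torsion of $CH^2(X)$ is finite \cite{CTR}.

(b) Over a $p$-adic field the cycle map modulo $n$ need not be injective \cite{PS}. The group $CH_0/n$ of a surface is finite for $n$ prime to $p$ \cite{SaSu}, and Saito and Sato \cite{SS} determine the prime-to-$p$ unramified $H^3$ of a good model.

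(c) The analogue over global function fields concerns threefolds over finite fields \cite{CTK}. For recent progress, partly conditional on the Tate conjecture, see \cite{ScSu} and \cite{TX}.

(d) Finiteness of Tate--Shafarevich groups, combined with twisting, yields points or zero-cycles of degree one on certain surfaces dominated by products of curves \cite{SD,HS,CTSS}.

\medskip

In this article we treat all surfaces. For a prime $\ell$, consider the hypothesis
\begin{equation}\tag{F$_\ell$}\label{F}
\text{$\Sha(A/K)\{\ell\}$ is finite for every abelian variety $A$ over every number field $K$.}
\end{equation}

\begin{thm}\label{MW}
Assume \eqref{F}. Then $CH_0(X)/\ell^n$ is finite for every $n$. In particular $CH_0(X)\{\ell\}$ is the sum of a finite group and a divisible group, and the latter has finite index in the kernel of Jannsen's map on $CH_0(X)\{\ell\}$.
\end{thm}

\begin{thm}\label{LG}
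Assume \eqref{F}.

(a) The group $\Sha(X)\{\ell\}$ is finite. If \eqref{F} holds for all $\ell$, then $\Sha(X)$ is finite.

(b) Suppose that $X$ has a zero-cycle of degree one, that $\mathrm{NS}(\ov X)$ is torsion-free, and that $A_0(X)\to\Alb_X(k)$ is onto. Then $\Sha(X)\{\ell\}=0$.
\end{thm}

Part (b) applies to abelian surfaces and to products of two pointed curves. It also applies to every simply connected surface with a zero-cycle of degree one, for instance to K3 surfaces and to smooth surfaces in $\PP^3$ with a rational point.

These two theorems are conditional on \eqref{F}. The next one is unconditional.

\begin{thm}\label{W}
Let $\alpha\in\Sha(X)$. There is a smooth, projective, simply connected $k$-variety $W$ such that $W(\mathbf A_k)^{\Br}\ne\emptyset$ and $\alpha$ vanishes in $H^3_\nr(X\times W)$. If $\alpha$ has odd order, $W$ can be chosen with a closed point of odd degree.
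\end{thm}

The article is organized as follows.

In \S\ref{s2} we collect facts on complete intersection curves.

In \S\ref{s3} we prove a rigidity theorem for $H^3_\nr$ of a surface along certain non-local henselian pairs, and we deduce Theorem \ref{W}.

In \S\ref{s4} we find a curve $C$ in $W$, with a class in $H^2(C,\mu_\ell)$ of degree prime to $\ell$ whose Brauer class $\beta$ is everywhere locally trivial.

In \S\ref{s5} we write $\alpha$ as the corestriction of a class $\beta\cup(h)$ on an auxiliary surface. A norm principle shows that this class vanishes, which gives Theorem \ref{LG}.

In \S\ref{s6} we prove Theorem \ref{MW}.

The appendix proves the norm principle, and the equality of period and index for $\beta$. It is the only place where \eqref{F} is used directly.

\medskip

We leave three questions open. Is $\Sha(X)$ always zero? Does Theorem \ref{MW} hold in higher dimension? Is the divisible part of $CH_0(X)\{\ell\}$ zero?

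\medskip

We fix some notation. All fields have characteristic zero. We write $G_k$ for the absolute Galois group of $k$ and $\ov V$ for $V\times_k\ov k$. ``Simply connected'' means geometrically connected and geometrically simply connected. The letter $\zeta$ denotes a primitive $\ell$-th root of unity. We use freely that Hilbert irreducibility conditions can be imposed by congruences at finitely many new places, so that they are compatible with weak and strong approximation \cite{Eke}.

For $V$ smooth, put $CH^2_L(V)=\mathbb H^4_{\text{\'et}}(V,\Z(2))$. By \cite[Theorem 1.1]{Kah}, the map from Zariski to \'etale motivic cohomology of weight two is bijective in degrees at most $3$, and there is an exact sequence
\begin{equation}\label{Kahn}
0\to CH^2(V)\to CH^2_L(V)\to H^3_\nr(V)\to0.
\end{equation}

\section{Curves and simply connected parameter spaces}\label{s2}

Let $V$ be a smooth, projective, geometrically connected $k$-variety of dimension $d\geq2$. Put $H_1(\ov V)=H^{2d-1}(\ov V,\widehat\Z(d))$, and let $\Theta_V$ be its torsion subgroup.

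\subsection{Null classes}
We call a zero-cycle \emph{null} if it has degree zero and its class in $H^1(k,H_1(\ov V))$ vanishes. For $d=2$ the same definition applies to $CH^2_L(V)$. Nullity is preserved by push-forward, base change and norms. It can be tested after a regular extension of $k$. Over a finitely generated field, a null zero-cycle has trivial Albanese image, by the Mordell--Weil--N\'eron theorem.

\subsection{Complete intersection curves}
Let $H_1,\dots,H_{d-1}$ be sufficiently ample line bundles. Their classes modulo $2$ may be prescribed. We use the following facts of Lefschetz theory. The members of a Lefschetz pencil are geometrically integral. The vanishing cycles are conjugate up to sign and generate the kernel of the push-forward on middle homology. Each of them has intersection number $\pm1$ with another one, because there are sections with an $A_2$ singularity.

Suppose that $V$ is simply connected, and let $D$ be a smooth complete intersection curve. There are sections with an $E_6$ singularity, so Janssen's theorem applies \cite[Th\'eor\`eme 3]{Bea}. It says that the monodromy group on $H_1(D,\Z)$ is the symplectic group or the stabilizer of a quadratic form modulo $2$. If $K_V+\sum H_i$ is divisible by $2$, then $D$ has a theta characteristic defined over $k$.

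We call a number field $k$ \emph{admissible} if $\ell=2$ or $[k(\zeta):k]=2$. A smooth projective curve over such a field, with Jacobian $J$, is \emph{$\ell$-general} if it has genus at least $5$ and:
\begin{itemize}
\item for $\ell$ odd, the image of $G_k$ on $J[\ell]$ contains the symplectic group;
\item for $\ell=2$, the curve has a theta characteristic over $k$, and the image contains the derived group $\Omega$ of the associated orthogonal group.
\end{itemize}
A \emph{nodal place} is a finite place $v\nmid\ell$, with only one place of $k(\zeta)$ above it, at which the curve has a regular model whose special fibre is geometrically integral with one node.

\begin{lemma}\label{curve}
Let $k$ be admissible, let $V$ be simply connected, and let $y_0,y_1\in V(k)$. There is an $\ell$-general curve in $V$ through $y_0$ and $y_1$, of arbitrarily large genus, with a nodal place outside any given finite set.
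\end{lemma}

\begin{proof}
The curves through the two points contain a Lefschetz pencil. Their discriminant has smooth points modulo every large place. Apply Hilbert irreducibility and weak approximation.
\end{proof}

\subsection{Twisted line bundles on curves}\label{Ysec}
Let $\mc A$ be an Azumaya algebra of degree at least $2$ on $V$. Suppose that $\mc A_E=\mc End(\mc F)$ over a finitely generated regular extension $E/k$. For an $\mc A$-module $\mc N$, define $\mc N'$ by $\mc N_E=\mc F\otimes\mc N'$.

Fix $m\gg0$. Let $Y$ be the $k$-variety that parametrizes the equations of a smooth complete intersection curve $D$, together with a quotient $\mc A|_D\to\mc N$ such that $\mc N'$ is a line bundle of degree $m$. For $y\in Y$, let $\gamma(y)$ be the zero-cycle class $c_1(\mc N')$ on $V$. A change of $\mc F$ changes $\gamma$ by a constant. So $\gamma$ induces a $k$-morphism from $Y$ to a torsor under $\Alb_V$.

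\begin{lemma}\label{Y}
(a) Each fibre $Y'$ of this morphism is smooth and geometrically connected. If $Y^c$ is a smooth compactification of $Y'$, then $\gamma$ induces an isomorphism $\pi_1(\ov{Y^c})\simeq\Theta_V$.

(b) Let $k$ be a number field and let $y_0,y_1\in Y(k)$ be such that $\gamma(y_1)-\gamma(y_0)$ is null. Then $y_0$ and $y_1$ lie in the same fibre. They lift to rational points of a simply connected finite \'etale cover of $Y^c$.
\end{lemma}

\begin{proof}
(a) We work over $\mathbb C$. The fibre of $Y'$ over a curve $D$ is open in a projective bundle over a torsor under the abelian variety $K=\Ker(J_D\to\Alb_V)$. The fundamental group of the space of smooth curves is normally generated by meridians of the discriminant. At a general point of the discriminant the curve is integral and its Picard scheme maps smoothly onto the Albanese torsor, so $Y^c$ has local sections there. Hence $H_1(K)\to\pi_1(Y^c)$ is onto, and the monodromy acts trivially on the image.

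If $\delta,\delta'$ are vanishing cycles with $\langle\delta,\delta'\rangle=\pm1$, then $\delta=\pm(T_\delta\delta'-\delta')$ dies in $\pi_1(Y^c)$. The quotient of $H_1(K)$ by the vanishing cycles is $\Theta_V$, and its map to $H_1(V)$ through $\gamma$ is the inclusion. This proves (a).

(b) Take the $k$-form of the universal cover that has a rational point above $y_0$. Its fibre above $y_1$ has a class in $H^1(k,\Theta_V)$, whose image in $H^1(E,H_1(\ov V))$ is the class of $\gamma(y_1)-\gamma(y_0)$. This map is injective, because the Tate module of $\Alb_V$ has no invariants.
\end{proof}

\section{Rigidity and splitting varieties}\label{s3}

In this section $X$ is a smooth projective surface over a field $k$. It need not be geometrically connected.

\subsection{Relative $K$-theory}
The first lemma removes obstructions by elementary transformations, as in \cite{Art} and \cite{dJ}.

\begin{lemma}\label{lift}
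Let $(B',\mathfrak b)$ be a henselian pair of $k$-algebras, and put $B=B'/\mathfrak b$. Then $K_0(X_{B'})\to K_0(X_B)$ is surjective.
\end{lemma}

\begin{proof}
We may assume that $X$ is geometrically connected. A vector bundle $\mc E$ on $X_B$ comes from $X\times T$, with $T$ affine of finite type. Classes coming from $X$ lift. So we may assume that $\mc E$ has rank greater than $\dim T$ and that $\mc E^\vee$ is generated by a finite-dimensional space $\Lambda$.

Consider the pairs $(b,[\varphi])$, where $b\in T$ and $\varphi\colon\mc E_b\to\mc E_b\otimes\omega_X$ is non-zero and traceless. They form a scheme of finite type. Given such a pair, a general $(x,\lambda)\in X\times\Lambda$ has the property that $\varphi(x)$ does not preserve $\Ker\lambda(x)$. Moreover $\lambda$ is then nowhere zero on $x\times T$. By noetherian induction, finitely many distinct closed points $x_i$ and elements $\lambda_i\in\Lambda\otimes k(x_i)$ exclude all pairs.

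Let $\mc E'$ be the kernel of $\mc E\to\bigoplus\OO_{x_i\times T}$. It is a flat family of torsion-free sheaves, and by Serre duality $\mathrm{Ext}^2(\mc E'_b,\mc E'_b)_0=0$ for all $b$. Such sheaves are unobstructed, since $\Pic_X$ is smooth \cite{Art}. So $\mc E'$ is given by a $B$-point of a smooth open subset of a Quot scheme. This point lifts to $B'$ by Elkik's theorem \cite{Elk}, applied to an affine Jouanolou torsor over that open set.
\end{proof}

\begin{prop}\label{Krel}
Let $(S,\mathfrak a)$ be a henselian pair, where $S$ is a filtered colimit of smooth $k$-algebras and $R=S/\mathfrak a$ is semi-local. Then $K_0(X_S,X_R;\Z/n)=0$.
\end{prop}

\begin{proof}
For an $S$-scheme $T$, put $\Phi(T)=KH_0(X_T,X_{T_R})$. This functor is homotopy invariant and has transfers for finite flat maps. Lemma \ref{lift} gives $K_{-1}(X_S,X_R)=0$, and $K/n=KH/n$ by \cite{Wei81}. It therefore suffices to show that the image in $\Phi(S)$ of any $\kappa\in K_0(X_S,X_R)$ is divisible by $n$.

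Let $\Spec B\subset\A^1_S$ be the union of $\A^1_R$ and the sections $0$ and $1$. If $I,J$ are ideals of a ring $B_0$ with $I\cap J=0$, then $K_i(B_0,I)\to K_i(B_0/J,I)$ is bijective for $i\le1$ and surjective for $i=2$ \cite[III.5.8]{Wei13}. Since $X$ is covered by three affine open sets, Zariski descent shows that
\[K_0(X_B,X\times\A^1_R)\to K_0(X_S,X_R)^2\]
is surjective. Lift $(0,\kappa)$. By Lemma \ref{lift}, the image of this lift in $K_0(X_B)$ extends to $X_Z$, for some affine \'etale neighbourhood $Z\to\A^1_S$ of $\Spec B$. We have $Z_R=\A^1_R$, and $Z$ has two sections $s_0,s_1$. The extended class vanishes over $Z_R$, so it comes from some $x\in\Phi(Z)$. The ambiguity lies in $KH_1(X\times\A^1_R)=KH_1(X_R)$. Hence $\kappa=s_1^*x-s_0^*x$ in $\Phi(S)$.

We claim that, after shrinking $Z$ around $\Spec B$, there is a projective $S$-curve $Z^c\supset Z$ whose boundary $\partial$ is finite over $S$. To see this, descend to a smooth integral base and take any integral projective compactification. The maps $H^1(\OO(ms_0))\to H^1(\OO((m+1)s_0))$ are surjective, hence bijective for large $m$. So $\OO(ms_0)$ is globally generated. The Stein factorization of the resulting morphism contracts exactly the vertical curves that miss $s_0$. These curves meet the boundary, and they miss $\A^1_R$. The image of the boundary is disjoint from an ample divisor, so it is finite. Removing its preimage from $Z$ proves the claim.

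We now apply Suslin's rigidity argument \cite[\S4]{SV}. By proper base change and Gabber's affine base change \cite{Gab}, the group $\Pic(Z^c,\partial)/n$ embeds in
\[H^2(Z^c,j_!\mu_n)=H^2(Z^c_R,j_!\mu_n)=H^0(R,\Z/n),\]
and the embedding is given by the degree. So $s_1-s_0$ is divisible by $n$ in $\Pic(Z^c,\partial)$. Thus $s_1+nD_1$ and $s_0+nD_0$ are joined by an $\A^1$-family of divisors of $Z$, finite and flat over $S$, for suitable effective $D_0,D_1$. The transfer along such divisors is additive, because line bundles on finite $S$-schemes are trivial. Hence $s_1^*x-s_0^*x\in n\Phi(S)$.
\end{proof}

\subsection{Unramified cohomology}
Let $A$ be a finite product of finitely generated fields over $k$. Let $A_2$ be the total ring of fractions of $A\otimes_kA$, and let $\OO$ be the semi-local ring of $\A^1_{A_2}$ at $0$ and $1$. Put
\[R(A)=\{f\in\OO: f(0)\in A\otimes1,\ f(1)\in1\otimes A\}.\]
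Its spectrum is a germ of the join of $\Spec A$ with itself. The next statement is an analogue, for this non-local ring, of the restriction theorems of \cite{SS} and \cite{KEW}.

\begin{prop}\label{rig}
Suppose that $\alpha\in H^3_\nr(X)$ vanishes on $X_A$. Then there are a smooth, projective, geometrically connected $k$-variety $V$ and a morphism $\Spec R(A)\to V$ such that $\alpha$ vanishes on $X\times V$.
\end{prop}

\begin{proof}
Let $n\alpha=0$. Write $R=R(A)$ as a quotient of a polynomial ring over $k$, and let $S$ be the henselization of that ring along $R$. It suffices to show that $\alpha$ vanishes on $X_S$. Indeed it then vanishes over a smooth $k$-algebra mapping to $R$, and $\Spec R$ is geometrically connected.

For a cohomology theory $\mathbf E$, let $\mathbf E_\rel$ be the homotopy fibre of
\[\mathbf E(X_S)\to\mathbf E(X_\OO)\times_{\mathbf E(X_{A_2})^2}\mathbf E(X_A)^2.\]
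Both $K/n$ and \'etale cohomology with finite coefficients satisfy excision for Milnor squares \cite{Wei81,BM}. So $\pi_0(K/n)_\rel=0$ by Proposition \ref{Krel}. Relative \'etale cohomology vanishes by proper and affine base change.

All schemes in the diagram are limits of smooth ones. Hence $(K/n)_\rel$ carries the motivic filtration $F^j$, with graded pieces $\Z/n(j)[2j]$ \cite{Lev}. For $j\le2$, the cone of the map from $\Z/n(j)$ to its \'etale version lies in degrees greater than $j$, with first cohomology sheaf $\mc H^{j+1}(\mu_n^{\otimes j})$. Therefore $H^{2j-1}_\rel(\Z/n(j))=0$ for $j=0,1$, and
\begin{equation}\label{H4}
H^4_\rel(\Z/n(2))=\Ker\big[H^3_\nr(X_S,\mu_n^{\otimes2})\to H^3_\nr(X_\OO,\mu_n^{\otimes2})\oplus H^3_\nr(X_A,\mu_n^{\otimes2})^2\big].
\end{equation}
The first statement shows that $\pi_0F^2$ injects into $\pi_0(K/n)_\rel=0$.

Next, $\pi_{-1}F^3=0$. We have $H^{2j+1}(X_S,\Z/n(j))=0$, so it suffices to check that $H^{2j}(\Z/n(j))$ of the fibre product vanishes for $j\ge3$. Every closed point $x$ of one of the two special fibres of $X_\OO$ lies on a curve that is finite over $\OO$ and transversal to the fibre at $x$. The normalization of this curve is semi-local. It follows that $CH^j(X_\OO)=0$ for $j\geq 3$. It also follows that
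\[H^5(X_\OO,\Z/n(3))\to H^5(X_{A_2},\Z/n(3))^2\]
is onto: the target is generated by pairs $(x,u)$ with $u\in\kappa(x)^*$, and such a pair lifts to a unit on the curve. The remaining groups vanish for dimension reasons.

So the group \eqref{H4} is a quotient of $\pi_0F^2=0$. It contains $\alpha$, because $\OO$ is an $A$-algebra.
\end{proof}

\subsection{Proof of Theorem \ref{W}}
The proof is valid when $X$ is not geometrically connected. The class $\alpha$ dies over a finite Galois extension of $k$. If its order is odd, it dies over the fixed field of a Sylow $2$-subgroup. Apply Proposition \ref{rig} to such a field. We get a variety $V_1$, which has points over almost all $k_v$.

For each remaining $v$, the class $\alpha$ dies over a finitely generated subfield of $k_v$. Apply the proposition to the product of these subfields and $k(V_1)$. We get a variety $V_2$ that kills $\alpha$ and has points everywhere locally. Here and below, closed points of odd degree are inherited by the Lang--Nishimura lemma.

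Now let $W'$ be any smooth, projective, geometrically connected variety that kills $\alpha$. Apply the proposition to $A=k(W')$, and assume, as we may, that $\dim V\ge2$. Form $Y$ as in \S\ref{Ysec}, with $\mc A=M_2(\OO_V)$. The ring $R(A)$ is semi-local with infinite residue fields. So the point $x\in V(R(A))$ lifts to $Y$: choose a smooth curve $D$ through $x$ and two sections generating $\OO_D(x)\otimes H_1^{\otimes a}$. We take $a$ divisible by the order of $\alpha$. Then $m$ is prime to that order, so $Y$ kills $\alpha$.

The Albanese map is constant on $\Spec R(A)$. We thus obtain a rational map
\[W'\times W'\times\PP^1\dashrightarrow Y^c,\]
whose restrictions to $0$ and $1$ factor through the first and the second projection respectively. This map is therefore trivial on geometric fundamental groups. It defines a section of $\pi_1(Y^c)\to G_k$. By Lemma \ref{Y}(a), the corresponding cover $W\to Y^c$ is finite, and $W$ is simply connected. The map lifts to $W$. Its two ends give maps $j_0,j_1\colon W'\dashrightarrow W$ with
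\begin{equation}\label{const}
\mathrm{pr}_1^*j_0^*b=\mathrm{pr}_2^*j_1^*b\quad\text{for all }b\in\Br(W).
\end{equation}

Apply this construction to $V_2$, and then again to the result. In the second application $W'$ is simply connected and has adelic points, so $\Pic(\ov{W'\times W'})=\Pic(\ov{W'})^2$. Then \eqref{const} shows that $j_0^*b$ is algebraic, with trivial class in $H^1(k,\Pic\ov{W'})$. So $j_0^*b$ is constant, and $j_0$ sends adelic points of $W'$ into $W(\mathbf A_k)^{\Br}$.\qed

\section{A locally trivial Brauer class on a curve}\label{s4}

\begin{prop}\label{beta}
Let $k$ be admissible. Let $W$ be smooth, projective and simply connected, with $W(\mathbf A_k)^{\Br}\neq\emptyset$. If $\ell$ is odd, assume that $W$ has a closed point of odd degree. After an admissible extension of $k$ of degree prime to $\ell$, there is an $\ell$-general curve $C$ with a morphism to $W$ such that:

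(i) $C$ has a nodal place, and a divisor of odd degree if $\ell$ is odd;

(ii) $C$ has a divisor of degree one over every completion;

(iii) there is a class $\xi\in H^2(C,\mu_\ell)$ of non-zero degree whose image $\beta\in\Br(C)$ vanishes over every completion.
\end{prop}

The idea is to divide $[\Pic^1]$ by $\ell$ at the cost of one auxiliary place, and then to pass to a congruent curve that degenerates at this place. The last step adapts Moret-Bailly's construction of integral points \cite{MB}.

\begin{proof}
\emph{Step 1: reduction to a surface.} We may assume $\dim W\geq2$. For $\ell$ odd, blow up a closed point of odd degree. We can then choose the $H_i$ so that the complete intersection curves have a theta characteristic if $\ell=2$, and a divisor of odd degree if $\ell$ is odd. Let $e$ be the degree of $H=H_{d-1}$ on these curves, and put $N=2e\ell$.

We retain only the existence of an adelic point orthogonal to $\Br(W)[2N]$. If $\dim W\geq3$, this property passes to a suitable member $W_t$ of a Lefschetz pencil. Indeed, $\Br(W)[2N]$ is finite modulo constants and all members are geometrically integral. So weak approximation on $t$ gives an adelic point of $W_t$ orthogonal to this group.

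Moreover, a class $x\in H^2(\ov{W_t},\mu_{2N})$ fixed by the monodromy comes from $\ov W$. Only the case $\dim W=3$ needs an argument. There $\langle x,\delta\rangle\delta=0$ for every vanishing cycle $\delta$, hence $\langle x,\delta\rangle=0$. For $t$ in a Hilbert set, the Hochschild--Serre spectral sequence now shows that $\Br(W)[2N]\to\Br(W_t)[2N]$ is onto. So we may assume that $W$ is a surface.

\emph{Step 2: a first curve.} Choose a Lefschetz pencil $\mc C\to\PP^1$ whose discriminant is a closed point $\mathfrak m\in\A^1$ that stays irreducible over $k(\zeta)$. Put $U=\PP^1\setminus\mathfrak m$. Let $\mc J/U$ be the Jacobian, and let $\mc P\subset\Pic^1$ be the $\mc J[e]$-torsor of $e$-th roots of $H$.

Let $\Pi_1\subset\pi_1(\ov U)$ be the kernel of the action on $\mc J[Ne]$ and $\mc P$, and put $\Pi_2=[\Pi_1,\Pi_1]\Pi_1^{\ell^2}$. Fix a connected Galois cover $U'\to U$ that trivializes $\mc J[Ne]$ and $\mc P$, whose geometric components correspond to $\Pi_2$, and whose cusps are rational over its field of constants.

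We claim that there is $u_0\in U(k)$, with fibre $C_0$ and Jacobian $J_0$, such that:
\begin{itemize}
\item the fibre of $U'$ at $u_0$ is the spectrum of a field $k'$;
\item $C_0$ has adelic points and a nodal place;
\item the Cassels--Tate pairing $\mu(b)=\langle[\Pic^1_{C_0}],b\rangle$ vanishes for every $b\in\Sel_N(J_0)$ that dies over $k'$.
\end{itemize}

Since $H^3(k(t),\mathbb G_m)=0$, each element of the finite group $H^1(\Gal(U'/U),\mc J[N])$ gives a Brauer class $b$ on the generic fibre. Its residues over $U$ are constant along the fibres.

Suppose that the residue of $b$ over $\mathfrak m$ is geometrically non-trivial. We then require $u_0$ to meet $\mathfrak m$ transversally at a large, sufficiently split place $v$. By the Weil bounds on the nodal fibre, $b$ is non-constant on $C_0(k_v)$. So it does not specialize to a Selmer class.

By Faddeev's exact sequence, the other classes can be chosen in $\Br(\mc C_{\A^1})[2N]$. Harari's formal lemma \cite[\S13.4]{CTSk} gives an adelic point of $\mc C_{\A^1}$ orthogonal to them. Approximate its image in $\A^1$ strongly, away from one large place that splits their residues at $\infty$. All fibres are geometrically integral, so $C_0$ has an adelic point orthogonal to these classes. By Manin's formula for the Cassels--Tate pairing, the third condition holds. The first condition and the nodal place are obtained by further congruences.

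\emph{Step 3: an auxiliary place.} Consider the scheme of isomorphisms between $(\mc J[Ne],\mc P)$ and its fibre at $u_0$. Let $B\to U$ be the component through the identity point $o$. It is a geometrically connected curve, with smooth completion $B\cup\partial$. Let $B^+\to B$ be the pull-back of multiplication by $\ell^2$ on the generalized Jacobian with modulus $\partial$, along $u\mapsto[u]-[o]$. Over $k'$ it is a component of $U'$, so its cusps are $k'$-rational. Fix one of them, and let $\delta\in J_0[N]$ be its vanishing cycle.

The conjugates of $\delta$ generate $J_0[N]$. So if $b\in\Sel_N(J_0)$ satisfies $\langle b(\sigma),\delta\rangle=0$ for all $\sigma\in G_{k'}$, then $b$ dies over $k'$ and $\mu(b)=0$. By duality, some $\sigma\in G_{k'}$ satisfies $\langle b(\sigma),\delta\rangle=\mu(b)$ for all $b$. Let $q$ be a large place with Frobenius $\sigma$. For a suitable totally ramified character $\chi$ of order $N$, the local pairing of $b$ with $\chi\otimes\delta$ equals $\mu(b)$.

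Poitou--Tate duality and the definition of the Cassels--Tate pairing \cite[I.6]{Mil} now give a lift $\kappa\in H^1(k,J_0[Ne])$ of $[\mc P_{u_0}]$. It satisfies the Kummer condition at all $v\neq q$, and
\[\kappa_q=\pm\chi\otimes\delta+\nu\otimes a,\]
with $\nu$ unramified of order $N$ and $a\in J_0[N]$. Kummer images are isotropic. So the reciprocity law for $\kappa\cup\kappa$ gives $2e\langle\delta,a\rangle=0$ in $\Z/N$.

Put $\kappa'=2e\kappa\in H^1(k,J_0[\ell e])$. It is a lift of $[\mc P_{u_0}]$, and $\kappa'_q=\pm\chi\otimes\delta'+\nu\otimes a'$ with $\delta',a'$ orthogonal in $J_0[\ell]$. For every point $u$ of $B$, the class $\kappa'$ defines a torsor $P_u$ under $\mc J_u$ with $\ell[P_u]=[\Pic^1_{\mc C_u}]$.

\emph{Step 4: moving the curve.} Let $u_q\in B(k_q)$ be the image of a point of $B^+(k_q)$ close to the chosen cusp. The Jacobian at $u_q$ has split semistable reduction. Its toric $\ell$-torsion is $\langle\delta'\rangle$, and its finite $\ell$-torsion is $\delta'^\perp$. By Hilbert's Theorem 90 and Lang's theorem, $P_{u_q}$ is trivial.

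Fix a large $r\equiv1\pmod{\ell^2}$. Consider the affine space of functions $s\in H^0(\OO(r\,o))$ with $s|_\partial=1$, regarded as sections of $\OO(r\,o)$. We impose local conditions that make $P_u$ trivial at every local zero $u$ of $s$.
\begin{itemize}
\item At $q$, choose an extension $K_q/k_q$ of degree $\ell^2$ that kills $\kappa'_q$. The class $r[o]-[u_q]$ is divisible by $\ell^2$ in the Picard group with modulus $\partial$, hence is a norm from $K_q$. So some $s_q$ has reduced divisor $u_q+N_{K_q/k_q}(D)$. We take $s$ close to $s_q$.
\item At the archimedean places and the other bad places, we take $s$ close to $1$. Its zeros are then close to $o$. At the nodal place we also require a simple rational zero.
\item At one good place where $\kappa'$ is trivial, we impose nothing.
\item At all other places we take $s$ integral. Its zeros are then points of good reduction, and $\kappa'$ is unramified.
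\end{itemize}
By strong approximation there is such an $s$ whose divisor is a closed point $u$ of degree $r$, with $k(u)$ linearly disjoint from $k'$. The curve $C=\mc C_u$ is $\ell$-general and satisfies (i) and (ii). Moreover $[\Pic^1_C]=\ell P$ with $P=[P_u]\in\Sha(J_C)$.

\emph{Step 5: the class $\xi$.} If $[\Pic^1_C]$ has order prime to $\ell$, then by (ii) there is a divisor of degree prime to $\ell$, and we take its class.

Otherwise, the $\ell$-primary part $P_\ell$ of $P$ defines a locally constant class $\beta\in\Br(C)$. The sum of its local invariants is $\pm\langle P_\ell,\ell P\rangle$, which is zero by skew-symmetry. So we can normalize $\beta$ to be locally trivial. Then $\ell\beta$ is constant and locally trivial, hence zero. Lift $\beta$ to $\xi\in H^2(C,\mu_\ell)$. If $\xi$ had degree zero, then $P_\ell$ would be congruent to an $\ell$-torsion class modulo $[\Pic^1_C]$. This would give $\ell P_\ell\in\ell^2\Z P_\ell$, hence $\ell P_\ell=0$, contrary to our assumption.
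\end{proof}

By the Hasse principle for Brauer groups, $\beta$ vanishes at every closed point of $C$. The next theorem is proved in the appendix.

\begin{thm}\label{twist}
Assume \eqref{F}, and let $C$ and $\beta$ be as in Proposition \ref{beta}.

(a) The class $\beta$ is represented by an Azumaya algebra of degree $\ell$.

(b) Let $Y$ be a smooth, projective, simply connected variety over a finite extension $k'$ of $k$, and let $y_0,y_1\in Y(k')$. There are a smooth, projective, geometrically connected curve $T\to Y$ over $k'$, points $t_i\in T(k')$ above $y_i$, and an integer $m$ prime to $\ell$, with the following property. The divisor $m(t_1-t_0)$ is linearly equivalent to a sum of norms of divisors of degree zero, from finite extensions of $k'$ that kill $\beta$.
\end{thm}

\section{The local-global theorem}\label{s5}

Let $X/k$ be as in the introduction. Let $\Sel(X)\subset CH^2_L(X)$ be the inverse image of $\Sha(X)$ in \eqref{Kahn}. It consists of the classes that are algebraic over every completion.

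\begin{thm}\label{null}
Assume \eqref{F}. If $\mathfrak z\in\Sel(X)$ is null, its image $\alpha\in\Sha(X)$ has order prime to $\ell$.
\end{thm}

To prove this we may assume $\ell\alpha=0$, and we must show that $\alpha=0$. We are free to make extensions of degree prime to $\ell$. So assume that $k$ contains the admissible field $\Q(\zeta+\zeta^{-1})$. Regard $X$ as a surface over that field, and apply Theorem \ref{W} and Proposition \ref{beta}.

After a further extension of $k$ of degree prime to $\ell$, we have a curve $C$ and classes $\xi,\beta$, defined over an admissible subfield of $k$. Theorem \ref{twist} applies to them, and $\alpha$ vanishes on $X\times C$. Let $\mc A$ be the algebra given by Theorem \ref{twist}(a). Let $E$ be the function field of the product of $C$ and a component of its $\beta$-twisted Picard scheme. Then $\mc A_E=\mc End(\mc F)$, and we use the notation $\mc N'$ of \S\ref{Ysec}.

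\subsection{Split cycles}
Let $V$ be a smooth projective $k$-variety with a morphism to $C$. A one-cycle $Z=\sum n_RR$ on $V$ is \emph{split} if $\ell\mid n_R$ whenever $\beta_{k(R)}\neq0$.

For such a cycle, choose on the normalization of each $R$ an $\mc A$-module $\mc N_R$, possibly virtual, such that $\mc N'_R$ has rank $n_R$. Put
\[\epsilon(Z)=\sum_Rc_1(\mc N'_R)\in CH_0(V_E)/CH_0(V).\]
Two choices differ by modules of finite length. Since $\beta$ vanishes at closed points, $\epsilon(Z)$ is well defined. It is additive and commutes with push-forward. We say that it is null if it has a null representative.

\begin{prop}\label{surf}
Let $V$ be a geometrically connected surface, and let $h\in k(V)^*$. Suppose that $\dv h$ is split and that $\epsilon(\dv h)$ is null. Then $\beta\cup(h)=0$ in $H^3(k(V),\mu_\ell^{\otimes2})$.
\end{prop}

\begin{proof}
Write $\dv h=Z_1-Z_0$ with $Z_i$ effective and split. Choose $\mc A$-modules $\mc M_i$, pure of dimension one, such that $\mc M'_i$ has cycle $Z_i$. The class $[\mc M_1']-[\mc M'_0]$ lies in $CH_0(V_E)\subset K_0(V_E)$ and represents $\epsilon(\dv h)$. We may add to both $Z_i$ the $\ell$-fold multiple of a curve, and we may pass to submodules of finite colength. So we can assume that this class is null.

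Let $\mc E_i$ be the kernel of a surjection $\mc A(-a)^r\to\mc M_i$. It is locally free. For $b\gg0$, take general maps $\varphi_i\colon\mc E_i\to\mc A(b)^r$, with cokernels $\mc N_i$. Then $\mc N_i'$ is a line bundle on a smooth curve $D_i$, and $[\mc N_1']-[\mc N'_0]=[\mc M_1']-[\mc M_0']$. Moreover $D_1-D_0=\dv h'$, where $h'/h$ is a quotient of reduced norms. So $\beta\cup(h')=\beta\cup(h)$.

After a large twist, each $\mc N_i$ is a quotient of $\mc A|_{D_i}$. We obtain two points $y_0,y_1$ as in Lemma \ref{Y}(b). Apply Theorem \ref{twist}(b) to their lifts. We get a curve $T$ and a function $f\in k(T)^*$, such that $\dv f-m(t_1-t_0)$ is a sum of norms from fields that kill $\beta$.

Let $\mc D\subset V\times T$ be the induced family of curves. It is integral, and $\beta$ vanishes in $k(\mc D)$. Choose a function $s$ with divisor $\mc D-D_0\times T+V\times\mathfrak e$, where $\mathfrak e$ avoids all points of $T$ used so far. Apply Weil reciprocity to $s$ and $f$ on the curve $T_{k(V)}$. It shows that $h'^m$ is the product of a constant $a\in k^*$ and of norms from extensions of $k(V)$ that kill $\beta$. Finally $\beta\cup(a)=0$, by Kato's Hasse principle for $H^3(k(C),\mu_\ell^{\otimes2})$ \cite[Theorem 0.8]{Kat}.
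\end{proof}

\subsection{Chains on $X\times C$}
A \emph{chain} is a finite sum $c=\sum(S,h_S)$, where $S\subset X\times C$ is an integral surface and $h_S\in k(S)^*$. Put
\[\omega(c)=\sum\mathrm{cor}_{k(S)/k(X)}\big(\beta\cup(h_S)\big)\in H^3(k(X),\mu_\ell^{\otimes2}),\]
where the sum runs over the surfaces $S$ that dominate $X$.

Call a chain \emph{negligible} if it is a sum of tame symbols of elements of $K_2(k(X\times C))$, of $\ell$-fold multiples of chains, and of terms $(S,h_S)$ with $\beta_{k(S)}=0$. A negligible chain has $\omega(c)=0$; for tame symbols this is reciprocity on $C_{k(X)}$. Its divisor is split and satisfies $\epsilon(\dv c)=0$, since on a resolution of $S$ this class is the product of a first Chern class with a principal divisor.

\begin{lemma}\label{chain}
There is a chain $c$ such that $\dv c$ is split, $\epsilon(\dv c)$ is null, and $\omega(c)$ is a multiple of $\alpha$ by an integer prime to $\ell$.
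\end{lemma}

\begin{proof}
The class $\ell\mathfrak z$ is that of a null zero-cycle $z$. Take a smooth curve through its support and apply \S\ref{Ysec} to $M_2(\OO_X)$. This gives $z=\gamma(y_1)-\gamma(y_0)$. By Lemma \ref{Y}(b) and Theorem \ref{twist}(b), after multiplying $\mathfrak z$ by an integer prime to $\ell$, we may assume that
\[z=\sum N_{L_i/k}(z_i),\]
where each $L_i$ kills $\beta$. The cycles $z_i$ are null, because they come from cycles of degree zero on a simply connected variety. So $z\times C$ is split. The class $\epsilon(z\times C)$ is a sum of norms of exterior products $z_i\times d_i$, hence is null.

For $T$ smooth, consider the homotopy fibre $\mc E(T)$ of
\[R\Gamma_{|z|\times T}(X\times T,\Z(2))\oplus R\Gamma(X\times T,\Z(2))\xrightarrow{(1,-\ell)}R\Gamma(X\times T,\Z(2)),\]
in the Zariski or the \'etale topology. The group $H^4(\mc E(T))$ maps to $H^3((X\setminus|z|)\times T,\Z/\ell(2))$. The pair $(z,\mathfrak z)$ lifts to an \'etale class over $k$, whose image at the generic point of $X$ is $\pm\alpha$.

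By the comparison recalled in \eqref{Kahn}, the obstruction to this class coming from the Zariski topology over $T$ is $\alpha\in H^3_\nr(X\times T)[\ell]$. It vanishes for $T=C$. Passing to the Gersten complex, we get a chain $c$ and a cycle $\Gamma$ such that
\[\dv c=\ell\Gamma-z\times C,\]
where $\Gamma$ has class $\mathfrak z$ in $CH^2_L(X\times C)$, and $c$ has class $\pm\alpha$ in $H^3(C_{k(X)},\mu_\ell^{\otimes2})$.

Take the cup product of this last class with $\xi$ and push it forward to $k(X)$. This gives $\omega(c)=\pm(\deg\xi)\alpha$. Finally $\epsilon(\ell\Gamma)=\Gamma\cdot c_1(\mc F^\vee)$ has the cohomology class of $\mathfrak z\times c_1(\mc F^\vee)$, so it is null.
\end{proof}

The next lemma replaces $c$ by a single function on a single smooth surface. It uses that $\beta$ vanishes on the complement of a suitable affine open set.

\begin{lemma}\label{merge}
Let $c$ be a chain with split divisor, and let $x_1,\dots,x_r$ be closed points of $X\times C$. There are a smooth, projective, geometrically connected surface $V$, a morphism $\pi\colon V\to X\times C$ and a function $h\in k(V)^*$ such that:

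(i) $\dv h$ is split and $c-\pi_*(V,h)$ is negligible;

(ii) $H_1(\ov V)\to H_1(\ov{X\times C})$ is an isomorphism;

(iii) each $x_i$ lifts to a point of $V$ with the same residue field.
\end{lemma}

\begin{proof}
Let $L=k(\vartheta)$ be a Galois extension that kills $\beta$. Let $s_0$ be the norm of a general section of a very ample bundle on $X_L$, and let $s_1$ be a general section over $k$ of the same bundle as $s_0$. Consider the ample curve $\Sigma\subset X$ defined by $N_{L/k}(s_0+\vartheta s_1)=0$. Each of its points has a residue field containing $L$. So $\beta$ vanishes at every point of $X\times C$ outside the affine surface
\[U=(X\setminus\Sigma)_{k(C)}.\]

\emph{The chain as a matrix.} Add to $c$ the norm from $L$ of a general chain, and then the $\ell$-fold multiple of a chain whose divisor on $U$ is a suitable complete intersection. We may then assume that $Z=(\dv c)|_U$ is effective and has a point of multiplicity one. Give $Z$ the structure of a curvilinear subscheme. Since $[\OO_Z]=0$ in $K_0(U)$, its ideal has a free resolution
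\[0\to\OO_U^N\xrightarrow{M}\OO_U^{N+1}\to I_Z\to0.\]

Let $\mathbf M$ be the affine space of such matrices, and let $\Delta$ be the locus of rank less than $N$. It is irreducible of codimension two. By localization, $H^1(\mathbf M\setminus\Delta,\mc K_2)$ is freely generated by a class $\kappa$ with boundary $\Delta$. In the same way, $H^1((\mathbf M\setminus\Delta)^2,\mc K_2)=\Z^2$. The map $SL_{N+1}\to\mathbf M\setminus\Delta$ is an affine bundle. Hence
\[(gM)^*\kappa=g^*\kappa+M^*\kappa\quad\text{for }g\in SL_{N+1}(U).\]

By the Hilbert--Burch theorem, $M^*\kappa$ has boundary $Z$. So $c-M^*\kappa$ lies in $H^1(U,\mc K_2)$. The natural map $SK_1(U)\to H^1(U,\mc K_2)$ is onto, since $U$ is a surface. After increasing $N$ and replacing $M$ by some $gM$, we have $c=M^*\kappa$ on $U\setminus Z$.

\emph{The surface.} Clear denominators along the complement of $U$, so that the entries of $M$ become sections of a sufficiently ample bundle on $X\times C$. For a general matrix of such sections, the equation $Mv=0$ defines a smooth complete intersection curve in $X\times C\times\PP^{N-1}$.

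Let $M_t$ be a general polynomial path of large degree, such that $M_1=M$ and $M_0$ is the standard inclusion on $U$. At $r$ further rational values of $t$, prescribe a smooth curve with a point above $x_i$ having the same residue field. Let $V\to\PP^1$ be a resolution of the closure of the generic member of this family. Then (iii) holds. Put $h=(t-1)/t$.

Over $U$, the fibre at $0$ is empty and the fibre at $1$ is $Z$. The total space is smooth along $Z$, since $Z$ is curvilinear and the path is general. So $\dv h$ is split.

Pull $\kappa$ back to $U\times\A^1$ along $M_t$ and multiply it by $h$. The reciprocity law on $\PP^1$ \cite{Ros} gives $\pm\pi_*(V,h)=M_1^*\kappa-M_0^*\kappa=c$ on $U$, modulo tame symbols. Comparing divisors shows that the sign is $+$. Terms supported outside $U$ are negligible, so (i) holds.

The fibre at $1$ has a component of multiplicity one. Hence $V\to\PP^1$ has at most one multiple fibre, and $H_1$ of a general fibre maps onto $H_1(\ov V)$. On a disc away from the prescribed values, paths of large degree can approximate a Lefschetz pencil. So the vanishing cycles of such a pencil die in $V$. This gives (ii).
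\end{proof}

\subsection{Proofs of Theorems \ref{null} and \ref{LG}}

\begin{lemma}\label{fg}
The quotients of $CH_0(X\times C)$ and of $\Sel(X)$ by their null classes are finitely generated.
\end{lemma}

\begin{proof}
A class of degree zero has an Albanese image in a Mordell--Weil group. For $\Sel(X)$, this is seen as follows. By Theorem \ref{W}, a class becomes algebraic over a regular extension. A multiple of its Albanese image is $k$-rational, so the image itself is.

The classes with trivial Albanese image map to $H^1(k,\Theta)$, where $\Theta$ is the torsion subgroup of $H_1$. They are locally algebraic, so their images are unramified outside a fixed finite set of places. These images therefore form a finite group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{null}]
Apply Lemma \ref{merge} to the chain $c$ of Lemma \ref{chain}, and to closed points that generate $CH_0(X\times C)$ modulo null classes. By (i), $\pi_*\epsilon(\dv h)=\epsilon(\dv c)$ is null. By (ii) and (iii), $\epsilon(\dv h)$ is null. Proposition \ref{surf} gives $\beta\cup(h)=0$. Hence $\omega(c)=0$, and so $\alpha=0$.
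\end{proof}

\begin{proof}[Proof of Theorem \ref{LG}]
By Lemma \ref{fg}, the image of the null classes has finite index in the torsion group $\Sha(X)$. By Theorem \ref{null}, this image has no $\ell$-torsion. This proves (a). Under the hypotheses of (b) we have $\Theta_X=0$, and every element of $\Sel(X)$ differs from a null class by a zero-cycle.
\end{proof}

\section{Zero-cycles modulo $n$}\label{s6}

We need the following local statement, also when $\ell$ is the residue characteristic.

\begin{prop}\label{local}
Let $X$ be a smooth, projective, geometrically connected surface over a local field $K$ of characteristic zero. Then $CH_0(X)/\ell$ and $H^3_\nr(X,\mu_\ell^{\otimes2})$ are finite.
\end{prop}

\begin{proof}
By \eqref{BO} it suffices to treat the first group. By the Merkurjev--Suslin theorem, $CH_0(X)[\ell]$ is a subquotient of the finite group $H^3(X,\mu_\ell^{\otimes2})$. So it suffices to show that $\mathrm{Hom}(A_0(X),\Z_\ell)$ has finite rank.

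By a norm argument we may assume that $X(K)\neq\emptyset$. The group $A_0(X)$ is generated by images of groups $J(K)$, with $J$ a Jacobian. This settles the case where $K$ is not $\ell$-adic. Otherwise $A_0(X)$ is a quotient of $A_0(V)$, where $V=R_{K/\Q_\ell}X$.

Let $V$ be any smooth, projective, geometrically connected $\Q_\ell$-variety with a rational point $P$, and let $\varphi\colon A_0(V)\to\Z_\ell$ be a homomorphism. We regard $\varphi$ as a function on $V(\Q_\ell)$. On each smooth curve $D\subset V$ with a rational point, $\varphi$ is a linear form in the logarithm of the Jacobian. So it is an integral of a regular $1$-form $\omega_D$.

We show by induction on $\dim V$ that $\varphi$ is locally analytic. Foliate a neighbourhood of a given point by smooth complete intersection curves $D_s$ of genus $g$. Choose nearby points $P_0,\dots,P_g\in D_0(\Q_\ell)$ such that the $\log(P_i-P_0)$ span the Lie algebra of the Jacobian. Smooth hypersurfaces transversal to $D_0$ at the $P_i$ cut out analytic sections $P_i(s)$. By induction, each $\varphi(P_i(s))$ is analytic in $s$. Hence $\omega_{D_s}$ is analytic in $s$, and so is $\varphi$.

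Next we show that $d\varphi$ is a rational form near $P$. Take a general linear projection $(x_1,\dots,x_d)$ to $\A^d$, \'etale at $P$, with $x(P)=0$. Let $D_c$ be the preimage of the line $x=\tau c$. The Taylor coefficients of $\omega_{D_c}$ in $\tau$ are polynomials in $c$, and finitely many of them determine $\omega_{D_c}$. So $\omega_{D_c}$ depends rationally on $c$. It follows that $\sum x_i\,\partial\varphi/\partial x_i$ is a rational function on $V$. The same holds with the centre moved to nearby points, and subtracting shows that each $\partial\varphi/\partial x_i$ is rational.

The rational form $d\varphi$ is regular on general curves, so it is regular. If it is zero, then $\omega_D=0$ for every smooth curve through $P$. Every zero-cycle lies on such a curve, so $\varphi=0$. Hence $\mathrm{Hom}(A_0(V),\Z_\ell)$ embeds in $H^0(V,\Omega^1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MW}]
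It suffices to treat $CH_0(X)/\ell$. Let $\mc X$ be a smooth projective model over a ring of $S$-integers in which $\ell$ is invertible. Let $\mc H\subset H^3(k(X),\mu_\ell^{\otimes2})$ be the group of classes unramified on $\mc X$. By the Merkurjev--Suslin theorem it embeds in $H^3_\nr(X)$.

For $v\notin S$, a class in $H^3(k_v(X),\Q_\ell/\Z_\ell(2))$ that is unramified on $\mc X_{\OO_v}$ is zero. This is the vanishing of Kato homology in degree $3$ proved by Saito and Sato \cite{SS}. So the kernel of
\[\mc H\to\prod_{v\in S}H^3_\nr(X_{k_v},\mu_\ell^{\otimes2})\]
lies in $\Sha(X)\{\ell\}$. By Theorem \ref{LG} and Proposition \ref{local}, the group $\mc H$ is finite.

The group $H^4(\mc X,\mu_\ell^{\otimes2})$ is finite. A cycle on $\mc X$ with trivial class in this group is the residue of a class in $H^3$ of the complement of its support. This class defines an element of $\mc H$, whose image under \eqref{BO} is the restriction of the cycle to $X$, up to sign. Since $CH^2(\mc X)\to CH^2(X)$ is onto, $CH^2(X)/\ell$ is finite.

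The group $CH_0(X)\{\ell\}/\ell$ embeds in $CH_0(X)/\ell$. So $CH_0(X)\{\ell\}$ is the sum of a finite group and a divisible group. Continuous cohomology has no non-zero divisible subgroup \cite[\S4]{Jan}, which gives the last assertion.
\end{proof}

\appendix
\section{Selmer groups of twists}

We prove Theorem \ref{twist}. The method of shrinking a Selmer group by twisting, and then using the parity of $\Sha$, is due to Swinnerton-Dyer; see \cite{SD,HS}. The local comparison of Selmer structures follows Mazur and Rubin \cite{MR}. We assume \eqref{F} throughout.

\subsection{Two situations}
Let $k$ be admissible. Put $F=k(\zeta)$ and $\lambda=1-\zeta$. We consider abelian varieties $A/k$ with an action of $\mu_\ell$ that makes $A_F$ a $\Z[\zeta]$-module. For $t\in k^*$, the twist $A^t$ satisfies $A^t[\lambda]=A[\lambda]$. Each $A$ comes with a class $\eta\in H^1(k,A[\lambda])$ whose image in $H^1(k,A)$ is locally trivial.

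\medskip

(I) There are two such pairs $(A_i,\eta_i)$, where $A_i$ is the kernel of the sum map $J_i^{\mu_\ell}\to J_i$. The $J_i$ are Jacobians of $\ell$-general curves of different genera. There are places $v_1,v_2\nmid\ell$, each with one place of $F$ above it, such that $J_i$ is semistable of toric rank one at $v_i$, and $J_1$ has good reduction at $v_2$. Here $A_i[\lambda]=J_i[\ell]$.

\medskip

(II) There is one pair, and $A$ is the Prym variety of a cover $\widetilde C\to C$ given by $y^\ell=g$. The curve $C$ is $\ell$-general with Jacobian $J$. The section $g\in H^0(C,H^{\otimes\ell})$ has simple zeros $p_1,\dots,p_r$, with $r$ large. If $\ell$ is odd, then $r$ is odd. If $\ell=2$, then $H$ is a square. There is an exact sequence
\[0\to J[\ell]\to A[\lambda]\to M_2\to0,\qquad M_2=\{a\in\mathbb F_\ell^r:\textstyle\sum a_i=0\}/\langle(1,\dots,1)\rangle.\]
We assume the following.
\begin{itemize}
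\item The zeros have Galois group $S_r$ over $F(J[\ell])$, and $p_1-p_2$ is not divisible by $\ell$ over $F(J[\ell],p_1,\dots,p_r)$.
\item At a nodal place $v_1$ of $C$, the zeros reduce to distinct smooth points.
\item If $\ell=2$, there is a good odd place $v_2$ at which exactly two zeros collide.
\end{itemize}
The class $\eta$ is defined as follows. Fix a $\mu_\ell$-gerbe on $C$ of non-zero degree. A twisted line bundle on $\widetilde C$ has a norm in $\Pic C$. Those with trivial norm form a torsor $\mc P$ under $A$, and $\eta$ is the class of its $\mu_\ell$-fixed locus. The fixed points are the bundles $N|_{\widetilde C}(-\sum a_i\tilde p_i)$, where $N$ is a twisted line bundle on $C$ with $N^{\otimes\ell}\simeq\OO(\sum a_ip_i)$.

\medskip

Let $K$ be the extension of $F$ generated by the $J_i[\ell]$ in case (I), and by $J[\ell]$ and the $p_i$ in case (II).

\begin{prop}\label{sel}
In both situations there are an extension $k_1/k$ of degree prime to $\ell$ and an element $t\in k_1^*$ such that each $\eta$ dies in $H^1(k_1,A^t)$. The algebra $L=k_1(t^{1/\ell})$ is a field, linearly disjoint from $K$. If $\ell$ is odd, each $v_i$ has a place of odd degree in $L$.
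\end{prop}

\begin{proof}
\emph{Step 1: the Selmer groups.} The ambient principal polarization induces an isogeny $\phi_1\colon A\to A^\vee$, with kernel $M_1=J[\ell]$. In case (II), let $\phi_2\colon A^\vee=A/M_1\to A/A[\lambda]$ be the isogeny with kernel $M_2$. Put $\theta=\zeta-\zeta^{-1}$ if $\ell$ is odd, and $\theta=2$ if $\ell=2$. Over $F$ we identify $A/A[\lambda]$ with $A$ by means of $\theta$. Then $\phi_2^\vee=\pm\phi_2$.

In each situation we thus have two isogenies $\phi$, with absolutely simple kernels $M$. Let $\Sel^t(M)\subset H^1(F,M)$ be the Selmer group of the twist of $\phi$ by $t$. Its local conditions $\Lambda^t_w$ are their own orthogonal complements. Let $\eta_M$ be the image of $\eta$ in $H^1(F,M)$, with the convention that $\eta_M=0$ for $M_1$ in case (II). Our aim is to find $t$ such that $\eta$ is locally trivial in $A^t$ and
\begin{equation}\label{goal}
\Sel^t(M)=\langle\eta_M\rangle\quad\text{for both modules }M.
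\end{equation}

All these modules are symplectic, except $M_2$ for $\ell$ odd. For the symplectic ones we have
\begin{equation}\label{par}
\dim\Sel^t(M)-\dim\Sel^{t'}(M)\equiv\sum_w\dim\Lambda_w^t/(\Lambda_w^t\cap\Lambda_w^{t'})\pmod2.
\end{equation}
For $\ell$ odd this is \cite[Theorem 1.4]{MR}. For $\ell=2$ it is \cite[Theorem 6.6]{Mor}, provided that the local conditions are Lagrangian for quadratic forms independent of $t$. We check this.

Each $\phi$ comes from a symmetric line bundle defined over $k$. For $\phi_1$, restrict a symmetric theta bundle; note that $\widetilde C$ has a theta characteristic. For $\phi_2$, descend $2\widetilde\Theta-\Nm^*\Theta$ from the Jacobian of $\widetilde C$; this bundle is trivial on $J$ because $J(k)[2]=0$. The theta group gives the required quadratic forms \cite[\S4]{PR}. The automorphism $-1$ acts on the theta group through a Galois-invariant character of $M$, hence trivially. So the forms do not depend on $t$.

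\emph{Step 2: the places that change parity.} Local Galois groups are solvable. So we can choose $k_1/k$ of degree prime to $\ell$, linearly disjoint from $K$ and from the splitting fields of the classes $\eta$, with places $w_i\mid v_i$ of $\ell$-power degree that have the following property. The decomposition group at $w_i$ acts on each $A[\ell^2]$ and on each torsor $\eta$ through a group of order prime to $\ell$. In particular $\eta$ vanishes at $w_i$. From now on we write $k$ for $k_1$.

Let $w$ be one of these places, and suppose that $A$ is semistable at $w$. Let $G$ be the absolute Galois group of $F_w$. Let $M^{\rm tor}\subset M^f=(M^{\rm tor})^\perp$ be the toric and finite parts of $M$. In our cases $\dim M^{\rm tor}\leq1$, and $G$ acts trivially on $M^{\rm tor}$.

Let $t$ be a uniformizer, with Kummer character $\chi$. The Kummer classes of the $\lambda$-torsion points give $\Lambda^t_w=\chi\cup M^G$. On the other hand $\Lambda^1_w$ contains $H^1(F_w,M^{\rm tor})$ by uniformization, and it contains the unramified classes of $M^f$ by Lang's theorem. Since $\Lambda^1_w$ is isotropic, $\Lambda^1_w\cap\Lambda^t_w=\chi\cup M^{\rm tor}$. For symplectic $M$ the space $M^G$ has even dimension. So the contribution of $w$ to \eqref{par} is $\dim M^{\rm tor}$.

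For the first module this dimension is $1$ at $w_1$ and $0$ at $w_2$. For the second module it is $1$ at $w_2$. To see this in case (II), note that at $w_1$ the $\ell$-torsion of the torus of $J$ maps into the torus of $A$. At $w_2$, the torus of $A$ meets $J[2]$ trivially, because the normalized special fibre is still a ramified cover.

\emph{Step 3: choosing primes.} Let $S$ contain the archimedean places, the places above $\ell$, the $w_i$, the bad places, and the places already used for twisting. Let $k_S$ be the maximal elementary abelian $\ell$-extension of $k$ unramified outside $S$. By class field theory, there is an element of $k^*$ with prescribed classes at $S$ and with divisor $q$ modulo $\ell$ outside $S$, as soon as the Frobenius of $q$ in $\Gal(k_S/k)$ takes the value dictated by these classes.

For $\ell$ odd, let $M^+=M$, and let $M^-$ be its twist by the character of $F/k$. Then $H^1(F,M)=H^1(k,M^+)\oplus H^1(k,M^-)$, and the Selmer groups decompose accordingly. For $\ell=2$ we omit the signs. The groups $H^1(K/k,M^\pm)$ vanish, with one exception: $H^1(K/k,M_2)$ is generated by $\eta_{M_2}$. For the symplectic group this follows from the central element $-1$, for $\Omega$ from \cite{JP}, and for $S_r$ from Shapiro's lemma.

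Let $\Gamma\subset G_k$ be the stabilizer of a point on each torsor $\eta$. In case (II), we take the stabilizer of a pair $(p_1,N)$ with $N^{\otimes\ell}\simeq\OO(dp_1)$, where $d$ is prime to $\ell$. The torsor of such $N$ gives a homomorphism $G_K\to M_1$. This homomorphism differs from its analogue for $p_2$, so it is independent of the restrictions of classes in $H^1(k,M_1)$. In particular, $\Gamma$ maps onto $\Gal(K/k)$ in case (I) and onto $\Gal(K/k(p_1))$ in case (II).

For these groups, the modules $M^\pm$ and $\mathbb F_\ell$ are absolutely simple and pairwise non-isomorphic. Therefore, given $\sigma\in\Gamma$, we can multiply it by an element of $\Gamma\cap G_K$ so as to prescribe:
\begin{itemize}
\item its values on finitely many classes of $H^1(k,M^\pm)$ that are independent modulo $\eta_M$;
\item its image in $\Gal(k_S/k)$, subject to compatibility on $k_S\cap K$.
\end{itemize}
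For $\ell$ odd we have $k_S\cap K=k$. For $\ell=2$ the places $w_i$ split in $k_S\cap K$, and we only use elements $\sigma$ whose image lies in the derived group. So compatibility always holds.

Let $q$ have Frobenius $\sigma\in\Gamma$, and let $t$ be ramified at $q$. Then $\eta_q=0$. Over the maximal unramified extension, the $\ell$-primary torsion of a twist is its $\lambda$-torsion. So $\Lambda^t_w$ is transverse to the unramified classes for $w\mid q$, provided in case (II) that the Frobenius of $w$ has no invariants on the other module. Suppose also that the current Selmer group maps onto the unramified classes above $q$. By Poitou--Tate duality, twisting at $q$ then replaces it by the kernel of this map. A module without invariants above $q$ keeps its Selmer group.

\emph{Step 4: proof of \eqref{goal}.} First choose $t$ to be a uniformizer at some of the $w_i$ and a local $\ell$-th power elsewhere in $S$. Let it ramify at one further prime, whose Frobenius lies in $G_F$ and has no invariants on either module. On $M_2$, an $(r-1)$-cycle has this property. By Step 2, we can arrange that $\dim\Sel^t(M)/\langle\eta_M\rangle$ is even for each symplectic $M$. The extra prime makes $L$ a field that is linearly disjoint from $K$.

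We now treat one module at a time. Each time we multiply $t$ by an element that is a local $\ell$-th power on $S$ and ramifies at one new prime. Its Frobenius $\sigma$ is chosen so that the other module has no invariants over $F$.

If $\ell=2$, choose $\sigma$ of odd order on $M$ with a two-dimensional fixed space. For $M_2$, take three cycles of odd length in $S_{r-1}$. By Step 3, the dimension of the Selmer group can be lowered by two.

If $\ell$ is odd and $M$ is symplectic, choose $\sigma\in G_F$ with a one-dimensional fixed space. If both signs contain a class outside $\langle\eta_M\rangle$, we lower the dimension for both signs. Otherwise one sign contains two independent such classes, and we lower its dimension by one. By \eqref{par} the dimension for the other sign goes up by one, which brings us back to the previous case.

If $\ell$ is odd and $M=M_2$, choose $\sigma\notin G_F$ with no eigenvalue $\pm1$ on $M_1$. Recall that $r$ is odd and divisible by $\ell$. On $M_2$, an $(r-1)$-cycle has $-1$ as a simple eigenvalue and does not have the eigenvalue $1$. For an $(r-2)$-cycle the opposite holds. So we can lower the dimension for either sign by one.

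After finitely many steps we reach \eqref{goal}. The class $\eta$ remains locally trivial in $A^t$.

\emph{Step 5: conclusion.} By \eqref{goal}, the $\lambda$-Selmer group of $A^t_F$ has dimension at most one. By \eqref{F}, the group $\Sha=\Sha(A^t/F)\{\ell\}$ is then a finite cyclic $\Z_\ell[\zeta]$-module. Let $\psi=\phi_1\theta^{-1}$ in case (I), where it is an isomorphism. Let $\psi=\phi_1$ in case (II), where it is injective on $\Sha$. In both cases $(x,y)=\langle x,\psi y\rangle$ is a perfect pairing on $\Sha$.

If $\ell=2$, this pairing is alternating, because $\psi$ comes from a line bundle defined over $k$ \cite{PSt}. Hence $\Sha=0$.

If $\ell$ is odd, let $\tau$ generate $\Gal(F/k)$. Put $\varepsilon=1$ in case (I) and $\varepsilon=-1$ in case (II). Then
\[(ax,y)=(x,\bar ay),\qquad(y,x)=\varepsilon(x,y),\qquad(\tau x,\tau y)=-\varepsilon(x,y).\]
Choose a generator $x$ with $\tau x=\pm x$. For every $a$ we get
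\[(ax,x)=-\varepsilon(\bar ax,x)=-\varepsilon(x,ax)=-(ax,x).\]
Hence $\Sha=0$ again. So $\eta$ dies in $H^1(F,A^t)$, and therefore in $H^1(k,A^t)$.
\end{proof}

\subsection{Proof of Theorem \ref{twist}(a)}
We use situation (II) for the gerbe $\xi$. We must choose $g$ so that $\mc P$ is everywhere locally soluble.

Let $S_0$ contain the archimedean places, the places above $\ell$, and the bad places of $C$ and $\xi$. Enlarge it so that the ring of $S_0$-integers is principal. For $v\in S_0$, the class $\xi_v$ is that of a divisor $D_v$. At the nodal place we may take $D_v$ supported on points with distinct smooth reductions. Take $H$ of large degree. If $g$ is close to a section that vanishes simply on the support of $D_v$, then $\mc P$ has a fixed point over $k_v$. This remains true after scaling $g$.

For $v\notin S_0$, it suffices that the reduction of $g$ has a simple zero. The special fibre of $\widetilde C$ is then geometrically integral, and the norm map on Picard schemes is smooth with connected kernel. Lang's theorem and Hensel's lemma give a point of $\mc P$.

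The sections without a simple zero lie in a closed subset of codimension at least two. Choose $g_0$ satisfying the conditions at $S_0$, and congruences at further places that force the assumptions of (II). Choose $g_1$ with a simple zero modulo each $v\notin S_0$ at which $g_0$ has none, and such that the line joining $g_0$ and $g_1$ misses the bad subset. For almost all $v$, this line misses the bad subset modulo $v$. Weak approximation on the line gives the required $g$, which we scale to be primitive outside $S_0$.

By Proposition \ref{sel}, after an extension of degree prime to $\ell$ the twist $\mc P^t$ has a rational point $\widetilde N$. So on the curve $\widetilde C^t$, the class $\beta$ equals a constant $b\in\Br(k)\{\ell\}$. Locally, $b$ is the obstruction to representing the Galois-invariant line bundle class $N_v\otimes\widetilde N^{-1}$, where $N_v$ is a twisted line bundle on $C_{k_v}$. This class has degree prime to $\ell$, and the genus of $\widetilde C$ is congruent to $1$ modulo $\ell$. So its Euler characteristic, which kills $b_v$, is prime to $\ell$. Hence $b=0$.

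Thus $\beta$ is split by a cover of degree $\ell$, after an extension of degree prime to $\ell$. So its index divides $\ell$, and a maximal order gives the required Azumaya algebra.\qed

\subsection{Proof of Theorem \ref{twist}(b)}
Apply Lemma \ref{curve} to $R_{k'/k}(Y\times\PP^2)$. We get an $\ell$-general curve $T/k$ with points $t_0,t_1$ and a morphism $T_{k'}\to Y$. We can arrange that $J_1=J_C$ and $J_2=J_T$ satisfy (I). It suffices to prove the assertion over $k$, since we can then extend scalars to $k'$.

By Proposition \ref{beta}(ii), the class $\beta$ comes from an element $\tilde\beta\in\Sha(J_1)\{\ell\}$, and every extension that kills $\tilde\beta$ kills $\beta$. We show that every $y\in J_2(k)$ has a multiple, by an integer prime to $\ell$, which is a norm from such an extension. We argue by induction on the order of $\tilde\beta$.

Suppose that $\tilde\beta\neq0$. Let $\eta_1\in\Sel_\ell(J_1)$ lift a multiple of $\tilde\beta$ of order $\ell$, and let $\eta_2$ be the Kummer class of $y$. Apply Proposition \ref{sel}. We have
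\[A_i^t=\Ker[R_{L/k_1}J_i\to J_i].\]
The vanishing of $\eta_1$ in $H^1(k_1,A_1^t)$ shows that the order of $\tilde\beta$ drops over $L$. The image of $\eta_2$ in $H^1(k_1,A_2^t)$ is the torsor of points with norm $y$. So $y=N_{L/k_1}(y')$ for some $y'\in J_2(L)$, and $[k_1:k]\,y=N_{L/k}(y')$.

The field $L$ is admissible, and the Jacobians still satisfy (I) over $L$. The induction hypothesis, applied to $y'$, completes the proof.\qed

\end{document}
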